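\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\mathbb P}
\newcommand{\e}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Logarithmic slowdown and localization for random walk\\
in random environment on the Sierpi\'nski gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X_t)$ be a random walk with i.i.d., uniformly elliptic jump rates on the
directed edges of the Sierpi\'nski gasket graph. Numerical work predicts that
asymmetric disorder makes diffusion on such fractals logarithmically slow, as
it does on the line. We prove this for disorder of any strength: the walk is
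recurrent, and almost surely its maximal displacement lies between two powers
of $\log t$. We also prove localization. With high probability, the walk has
spent almost all of its time within bounded distance of its present position,
and this position is one of boundedly many sites determined by the environment.
The walk is not reversible and has no explicit potential. The proofs use
instead a superadditivity property of stationary measures.
\end{abstract}

\section{Introduction}

Let $\G_0$ be the triangle with vertices $o=(0,0)$, $u_0=(1,0)$ and
$v_0=(1/2,\sqrt3/2)$. Put $u_n=2^nu_0$, $v_n=2^nv_0$ and
$\G_{n+1}=\G_n\cup(\G_n+u_n)\cup(\G_n+v_n)$. The union $\G$ of these graphs is
the Sierpi\'nski gasket graph. For each $n$, the construction divides $\G$ into
translates of $\G_n$ which meet only at their corners. We call them
\emph{$n$-cells}. An environment $\omega$ assigns a rate $\omega(x,y)$ to every
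directed edge, hence six rates to every $0$-cell. Under $P$, these six-tuples
are i.i.d. Given $\omega$, let $(X_t)_{t\ge0}$ be the Markov chain with these
jump rates and $X_0=o$. We write $P_\omega$ for its law and $\p$ for the law of
the pair $(\omega,X)$. We assume that
\begin{gather}
\text{the law of $\omega$ on $\G_0$ is invariant under permutations of }
\{o,u_0,v_0\};\label{sym}\\
P\big(\omega(o,u_0)+\omega(o,v_0)=\omega(u_0,o)+\omega(v_0,o)\big)<1;\label{nondeg}\\
\text{for some $\kappa>0$, all rates lie in $[\kappa,1/4]$.}\label{ell}
\end{gather}
Condition \eqref{sym} says that there is no preferred direction, and
\eqref{nondeg} says that the counting measure is not stationary. The value
$1/4$ in \eqref{ell} only fixes the unit of time. All three conditions hold
when the rates are themselves i.i.d., with any non-degenerate law on
$[\kappa,1/4]$.

On $\mathbb Z$, a recurrent walk in an i.i.d.\ environment moves a distance of
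order $(\log t)^2$ in time $t$ (Sinai \cite{sinai}). It stays at a bounded
distance from a site determined by the environment (Golosov \cite{golosov}),
and its maximal local time is infinitely often of order $t$
\cite{revesz,shi}. Logarithmic slowdown is also known on strips \cite{BG},
where a potential can be built from products of random matrices, and on trees
\cite{HS}, where the walk is reversible. On $\mathbb Z^d$ with $d\ge3$, by
contrast, weak isotropic disorder leaves the walk diffusive \cite{BK}.

On the gasket, simple random walk crosses an $n$-cell in a time of order $5^n$
\cite{BP}, and random conductances homogenize \cite{KK}. Asymmetric disorder is
expected to behave differently. From a weak-disorder expansion and
simulations, Juh\'asz \cite{juhasz} predicted that on fractals whose resistance
grows like a power of the distance, the \emph{logarithm} of the crossing time
grows like a power of the distance. The difficulty is that the gasket has
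cycles at all scales, so that neither reversibility nor the one-dimensional
methods are available. We know of no earlier proof, at any disorder strength,
that the displacement is smaller than every power of $t$.

Let $\tau_n$ be the hitting time of $\{u_n,v_n\}$, and let
$X_t^*=\max_{r\le t}\dist(o,X_r)$, where $\dist$ is the graph distance. Our
first theorem establishes the slowdown.

\begin{theorem}\label{t:slow}
For $P$-almost every $\omega$ the walk is recurrent. There is an absolute
constant $\beta<\infty$ such that, $\p$-almost surely for all large $t$,
\begin{equation}\label{polylog}
(\log t)^{5/4}\le X_t^*\le(\log t)^{\beta}.
\end{equation}
Moreover, there is a deterministic sequence $(s_n)$ such that
\begin{equation}\label{tight}
\lim_{A\to\infty}\liminf_{n\to\infty}\p\big(s_n/A\le\log\tau_n\le As_n\big)=1
\end{equation}
and, for an absolute constant $\alpha>0$,
\begin{equation}\label{growth}
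c\,2^{\alpha k}\le s_{n+k}/s_n\le C\,3^{k/2},\qquad n,k\ge0.
\end{equation}
\end{theorem}

Here and below, $c$ and $C$ are positive constants which may depend on the law
of $\omega$. Our second theorem concerns localization.

\begin{theorem}\label{t:loc}
For every $\eta>0$ there is $L<\infty$ such that, for all large $t$,
\begin{equation}\label{oneball}
\e\Big[\frac1t\int_0^t\one\{\dist(X_r,X_t)>L\}\,dr\Big]\le\eta,
\end{equation}
and there is a set $F_t=F_t(\omega)$ of at most $L$ sites with
$\p(X_t\in F_t)\ge1-\eta$. In particular, if $\xi^*(t)$ is the largest time
spent at one site during $[0,t]$, then
$\limsup_{t\to\infty}\xi^*(t)/t>0$, $\p$-almost surely.
\end{theorem}

Condition \eqref{nondeg} is necessary for the slowdown: without it,
\eqref{basic} and Lemma \ref{l:cell} give $E_\omega\tau_n\le C^{n+1}$. Two finer
questions remain open. We do not prove that $n^{-1}\log s_n$ converges, as the
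exact power law of \cite{juhasz} would require. Nor do we prove that $F_t$ can
be taken to be a single ball.

We now describe the argument. The role of the potential is played by the
logarithm $V$ of the stationary measure of a cell, and $s_n$ is the typical
oscillation of $V$ over the corners of an $n$-cell. The main task is to show
that these oscillations do not settle at a bounded size. The amount by which
one corner exceeds the other two turns out to be superadditive along the nested
cells $\G_n$. With small positive probability it can therefore be doubled
several times in a row. With probability bounded below, such a gain survives
any number of further levels. Since every level offers a new trial, large gains
eventually become typical.

For localization, we replace a cell around the most visited site by a trap. A
trap at level $l$ turns a near tie with a distant site into a lead of order
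$s_l$. Traps at well separated levels give disjoint events, so near ties must
be rare.

Section \ref{s:cells} collects estimates for cells. Sections \ref{s:growth}
and \ref{s:traps} carry out the two steps just described. Theorems
\ref{t:slow} and \ref{t:loc} are proved in Sections \ref{s:p1} and \ref{s:p2}.

\section{Cells}\label{s:cells}

\subsection{Traces}

A \emph{network} is an irreducible Markov chain on a finite set, with jump
rates $q$. Let $\sigma_B\ge0$ be the hitting time of a nonempty set $B$. The
\emph{trace} on $B$ is the chain observed while it is in $B$. Its rates are
\[
q^B(x,y)=\sum_zq(x,z)\,P_z(X_{\sigma_B}=y),\qquad x\ne y\in B.
\]
A trace of a trace is a trace, and a stationary measure restricts to a
stationary measure of the trace. If a network is a sum of networks which share
only vertices of $B$, their traces add. If the total rate out of each vertex is
at most $1$, as it is on $\G$, the same holds for every trace. In that case
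$q^B(x,y)$ is at least the product of the rates along any path from $x$ to $y$
whose intermediate vertices avoid $B$.

For $b\in B$ and $x\notin B$, let $g_b(x)$ be the mean time spent at $x$ by the
excursions from $b$ to $B$, per unit of time spent at $b$. On $B$, put
$g_b=\one_{\{b\}}$. If $f$ satisfies the balance equation
$f(x)\sum_yq(x,y)=\sum_yf(y)q(y,x)$ at every $x\notin B$, then
\begin{equation}\label{rep}
f=\sum_{b\in B}f(b)\,g_b.
\end{equation}
This gives the \emph{maximum principle}: the ratio of two positive such
functions attains its maximum and its minimum on $B$.

Let $\pi$ be a stationary measure, of total mass $|\pi|$. The commute time
identity \cite[Chapter 2]{AF} reads
\begin{equation}\label{commute}
R(x,y):=\frac1{\pi(x)\,q^{\{x,y\}}(x,y)}=\frac{E_x\sigma_y+E_y\sigma_x}{|\pi|}.
\end{equation}
Thus $R$ is a metric. Call $\pi(x)q(x,y)$ the \emph{flux} of the edge $(x,y)$;
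it is at most $1/R(x,y)$. If $x\in S$ and $y\notin S$, every commute between
$x$ and $y$ contains a jump out of $S$. Comparing long-run frequencies gives
\begin{equation}\label{cut}
\frac1{R(x,y)}\le\sum_{z\in S,\,z'\notin S}\pi(z)q(z,z').
\end{equation}

A \emph{$B$-forest} chooses one edge out of each vertex not in $B$, without
creating a cycle. Its weight is the product of the chosen rates.

\begin{fact}[{\cite[Chapter 6, Lemmas 3.1 and 3.3]{FW}}]\label{f:tree}
The measure $\pi(x)$ is proportional to the total weight of the
$\{x\}$-forests. The probability $P_x(X_{\sigma_B}=b)$ is the fraction of the
total weight of the $B$-forests carried by those in which $x$ leads to $b$.
\end{fact}

\begin{lemma}\label{l:pert}
Multiply each rate $q(x,y)$ by a factor in $[e^{-\delta_x},e^{\delta_x}]$, and
let $\delta=\sum_x\delta_x$. Then every ratio $\pi(x)/\pi(y)$ and every rate
$q^B(x,y)$ changes by a factor in $[e^{-2\delta},e^{2\delta}]$.
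\end{lemma}

\begin{proof}
A forest uses at most one rate out of each vertex, and a $B$-forest uses none
out of $B$. Apply Fact \ref{f:tree}.
\end{proof}

\subsection{Tilt and depth}

Consider a cell $T$ as a network by itself, and let $\partial T$ be its set of
corners. Normalize its stationary measure by $\min_{\partial T}\pi_T=1$, and
put $V_T=\log\pi_T$. Let $R_T$ be the metric \eqref{commute}. For
$B=\partial T$, write $k_T$ for the trace and $g_a^T$ for the functions in
\eqref{rep}. Define
\begin{align*}
\Theta(T)&=\max_{\partial T}V_T,&
\rho(T,a)&=V_T(a)-\max_{b\in\partial T\setminus\{a\}}V_T(b),\\
D(T)&=\max\Big\{1,\ \max_TV_T,\ \max_{x\ne y}\log R_T(x,y)\Big\},&
Z(T)&=\max_{a\ne b}\log\frac1{k_T(a,b)}.
\end{align*}
We call $\Theta(T)$ the \emph{tilt}, $\rho(T,a)$ the \emph{prominence} of the
corner $a$, and $D(T)$ the \emph{depth}. Note that $|\rho|\le\Theta\le D$. For
$T=\G_n$ and $a=o$ we write $\Theta_n,\rho_n,D_n,Z_n$. The mean time spent at
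$x$ before hitting $y$ is at most $\pi_T(x)R_T(x,y)\le e^{2D(T)}$, and an
$n$-cell has at most $3^{n+1}$ vertices. Together with \eqref{rep} this gives
\begin{equation}\label{basic}
\sum_{a\in\partial T}g_a^T(x)\le e^{D(T)},\qquad
E_x\sigma_{\partial T}\le3^{n+1}e^{2D(T)},\qquad x\in T.
\end{equation}

To \emph{balance} $T$ means to multiply its rates out of each corner $a$ by
$\pi_T(a)\in[1,e^{\Theta(T)}]$. The new stationary measure equals $1$ on
$\partial T$ and $\pi_T$ elsewhere, and all fluxes are unchanged.

\begin{lemma}\label{l:cell}
If $T$ is divided into cells $T_i$ of any levels, then
\begin{equation}\label{glue}
\Theta(T)\le6\sum_i\Theta(T_i).
\end{equation}
If $T_1,T_2,T_3$ are the three children of $T$ and $D^*=\max_iD(T_i)$, then
\begin{equation}\label{depth}
D(T)\le D^*+C\Big(1+\sum_i\Theta(T_i)\Big),\qquad Z(T)\le16D^*.
\end{equation}
\end{lemma}

\begin{proof}
Balance every $T_i$. The union then has a stationary measure equal to $1$ at
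all their corners and to $\pi_{T_i}$ inside $T_i$. Lemma \ref{l:pert} applies
with $\delta=3\sum_i\Theta(T_i)$ and gives \eqref{glue}.

For the children, it also gives $\max V_T\le D^*+2\delta$. Fix $x,y\in T$, and
let $B$ consist of $x$, $y$ and the six corners of the children. Each
$B\cap T_i$ has at most five points, so a cut of it contains at most six edges.
By \eqref{cut}, in the trace of $T_i$ on $B\cap T_i$, the edges of flux at
least $e^{-D^*}/6$ form a strongly connected graph. Hence $x$ is joined to $y$
by at most seven such edges, and $R(x,y)\le42e^{D^*}$ in the balanced union. By
Lemma \ref{l:pert}, $R_T(x,y)\le42e^{D^*+4\delta}$. This proves the bound on
$D(T)$.

If $x,y\in\partial T$, the path can be taken in the two children containing
them. It then avoids the third corner and has at most four edges, each of
original rate at least $e^{-2D^*}/6\ge e^{-4D^*}$. So
$k_T(x,y)\ge e^{-16D^*}$.
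\end{proof}

\section{Growth of the tilt}\label{s:growth}

\subsection{Superadditivity}

\emph{Layer} $j$ is the union of the two $j$-cells of $\G_{j+1}$ other than
$\G_j$. They meet at $m_j=u_j+v_j$. For $j<N$, let $A$ be the network formed by
the layers $j,\dots,N-1$, and let $V_A$ be the logarithm of its stationary
measure. Put
\[
\Delta_{j,N}=\min\{V_A(u_j),V_A(v_j)\}-\max\{V_A(u_N),V_A(v_N)\},
\qquad\Delta_j=\Delta_{j,j+1}.
\]

\begin{lemma}\label{l:super}
In every environment, $\rho_N\ge\rho_j+\Delta_{j,N}$.
\end{lemma}

\begin{proof}
Let $I=\G_j$, $V=V_{\G_N}$, $f_I=V-V_I$ and $f_A=V-V_A$. The trace of $\G_N$ on
$\{u_j,v_j\}$ is the sum of the traces of $I$ and $A$. In the stationary state
of $\G_N$, the net fluxes from $u_j$ to $v_j$ through $I$ and through $A$ add
up to zero. They have the signs of $f_I(u_j)-f_I(v_j)$ and $f_A(u_j)-f_A(v_j)$
respectively. We can therefore name the two vertices $x,y$ so that
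\begin{equation}\label{signs}
f_I(x)\le f_I(y),\qquad f_A(x)\ge f_A(y).
\end{equation}
By the maximum principle, $f_I(o)\ge f_I(x)$ and $f_A(b)\le f_A(x)$ for
$b\in\{u_N,v_N\}$. Hence
\[
V(o)-V(b)\ge V_I(o)-V_I(x)+V_A(x)-V_A(b)\ge\rho_j+\Delta_{j,N}.\qedhere
\]
\end{proof}

For a single layer, $m_j$ is a cut vertex. So on each of its two cells $T$, the
function $V_A$ agrees with $V_T$ up to a constant. Let $h_1$ be the decrease of
$V_A$ from $u_j$ to $m_j$, and $h_1'$ its decrease from $m_j$ to $u_{j+1}$.
Define $h_2,h_2'$ likewise with $v$ in place of $u$. The two pairs are i.i.d.,
and $\Delta_j=\min(h_1,h_2)+\min(h_1',h_2')$.

Let $t\ge0$. By \eqref{sym}, with probability at least $P(\Theta_j\ge t)/6$ the
numbers $h_1,h_1'$ are nonnegative and have sum at least $t$. Then one of them
is at least $t/2$. Similarly, $h_1\ge t$ and $h_1'\ge0$ with probability at
least $P(\rho_j\ge t)/2$. Therefore
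\begin{equation}\label{layer}
P(\Delta_j\ge t/2)\ge\frac{P(\Theta_j\ge t)^2}{144},\qquad
P(\Delta_j\ge t)\ge\frac{P(\rho_j\ge t)^2}4.
\end{equation}
Now $\Delta_j$ is independent of $\rho_j$, and $P(\rho_j\ge0)\ge1/3$. So Lemma
\ref{l:super} gives
\begin{equation}\label{double}
P(\rho_{j+1}\ge t/2)\ge\frac{P(\Theta_j\ge t)^2}{432},\qquad
P(\rho_{j+1}\ge2t)\ge\frac{P(\rho_j\ge t)^3}4.
\end{equation}

\subsection{Persistence over many layers}

Set $\delta_0=10^{-5}$. The point of the next estimate is that it does not
deteriorate with $N-j$.

\begin{lemma}\label{l:flat}
Let $1\le j<N$ and $s\ge1$. If $P(\Theta_m>s)\le\delta_0$ for
$m\in\{j-1,j,N\}$, then
\[
P(\Delta_{j,N}\ge-100s)\ge1/2000.
\]
\end{lemma}

\begin{proof}
Layer $j$ consists of six $(j-1)$-cells. The four which contain neither
$u_{j+1}$ nor $v_{j+1}$ form a chain $S_1,\dots,S_4$: there are vertices
$x_0=u_j,x_1,x_2=m_j,x_3,x_4=v_j$ with $x_{i-1},x_i\in\partial S_i$. Write
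$\|T\|=\max_{a\ne b}k_T(a,b)$ and $\gamma=\min_i\|S_i\|$. Consider the event
that
\begin{itemize}
\item all six cells have tilt at most $s$;
\item the two cells outside the chain have $\|T\|\le\gamma$;
\item for each $i$, one of the two rates between $x_{i-1}$ and $x_i$ equals
$\|S_i\|$.
\end{itemize}
By exchangeability of the six cells and by \eqref{sym}, its probability is at
least $(1-\delta_0)^6\,15^{-1}\,3^{-4}$. We claim that on this event
\begin{equation}\label{rung}
|V_A(u_j)-V_A(v_j)|\le96s.
\end{equation}

Balance $S_1,\dots,S_4$, and take the trace of the modified network $A$ on the
corners of the six cells. Let $\tilde\pi$ be its stationary measure. Let $J$ be
the part of the rates contributed by the $S_i$. It lives on their nine corners,
and $J(x):=\sum_yJ(x,y)=\sum_yJ(y,x)$. The remaining rate out of each of these
nine vertices is at most $2\gamma$. So at each of them
\[
\tilde\pi(x)\big(J(x)+2\gamma\big)\ge\sum_y\tilde\pi(y)J(y,x).
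\]
Thus $e^{-2\gamma t}\tilde\pi(Y_t)$ is a supermartingale for the chain $Y$ with
the transposed rates of $J$. The counting measure is stationary for $Y$. By
\eqref{commute}, each commute time between $x_{i-1}$ and $x_i$ is at most
$9/\gamma$. Jensen's inequality gives
\[
\tilde\pi(v_j)\ge\tilde\pi(u_j)\,E_{v_j}e^{-2\gamma\sigma_{u_j}}
\ge e^{-72}\tilde\pi(u_j),
\]
and the same holds with $u_j,v_j$ exchanged. Undoing the balancing costs $24s$
by Lemma \ref{l:pert}. This proves \eqref{rung}.

With probability at least $(1-\delta_0)^6/1215-2\delta_0\ge1/2000$, we have
\eqref{rung}, $\Theta_j\le s$ and $\Theta_N\le s$. The two differences in
\eqref{signs} then add up to at most $97s$. By the maximum principle, so do the
oscillations of $f_I$ and $f_A$. For $z\in\{u_j,v_j\}$ and $b\in\{u_N,v_N\}$ we
obtain
\[
V_A(z)-V_A(b)\ge[V(o)-V(b)]-[V_I(o)-V_I(z)]-97s\ge-99s.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:amp}
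For each $\theta\in(0,1)$ there is an integer $K(\theta)\ge1$, depending on
$\theta$ only, with the following property. If $s\ge1$ and
$P(\Theta_n\ge\theta s)\ge\theta$, then $P(\Theta_m>s)>\delta_0$ for some
$m\in[n,n+K(\theta)]$.
\end{proposition}

\begin{proof}
By \eqref{double}, there are $k\ge1$ and $\theta'>0$, depending on $\theta$
only, such that $P(\rho_{n+k}\ge300s)\ge\theta'$. Choose $K$ with
$(K-k-2)(\theta'/4000)^2>1/2$, and put $N=n+K$. Suppose that
$P(\Theta_m>s)\le\delta_0$ for all $m\in[n,N]$.

By Lemmas \ref{l:super} and \ref{l:flat} and independence,
$P(\rho_j\ge200s)\ge\theta'/2000$ for $n+k<j\le N$. By \eqref{layer},
\[
p_j:=P(\Delta_j\ge200s)\ge(\theta'/4000)^2.
\]
Let $j_*\le N-2$ be the first index with $\sum_{n+k<j\le j_*}p_j>1/2$. For
$n+k<j\le j_*$, let $E_j$ be the event that $j$ is the first index above $n+k$
with $\Delta_j\ge200s$, that $\Theta_j\le s$, and that
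$\Delta_{j+1,N}\ge-100s$. With probability at least $1/2$, no earlier index
qualifies. Since $\G_j$, layer $j$ and the later layers are independent,
\[
P(E_j)\ge(1/2-\delta_0)\,p_j/2000.
\]
The events $E_j$ are disjoint, and on each of them $\rho_N\ge99s$ by Lemma
\ref{l:super}. Hence $P(\Theta_N>s)\ge1/16000>\delta_0$, a contradiction.
\end{proof}

\subsection{The typical scale}

Define the non-decreasing sequence
\[
s_n=\min\{s\ge1:\ P(\Theta_m>s)\le\delta_0\text{ for all }m\le n\}.
\]
Proposition \ref{p:amp} implies that
\begin{equation}\label{small}
P\big(\Theta_n\ge\theta s_{n+K(\theta)}\big)<\theta,\qquad n\ge0,\ 0<\theta<1.
\end{equation}

\begin{proposition}\label{p:scale}
The sequence $(s_n)$ satisfies \eqref{growth}. For every $p<\infty$,
\begin{equation}\label{moments}
\|D_n\|_p+\|Z_n\|_p\le C_p\,s_n.
\end{equation}
For every $M<\infty$,
\begin{equation}\label{big}
\liminf_{n\to\infty}P(\rho_n\ge Ms_n)>0.
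\end{equation}
\end{proposition}

\begin{proof}
\emph{Lower bound in \eqref{growth}.} By \eqref{nondeg}, $P(\Theta_0>0)>0$. So
Proposition \ref{p:amp} with $s=1$ shows that $s_n>1$ for large $n$. For such
$n$, letting $s\uparrow s_n$ in the definition, we find $m\le n$ with
\begin{equation}\label{witness}
P(\Theta_m\ge s_n)\ge\delta_0.
\end{equation}
Apply Proposition \ref{p:amp} at level $m$ with $s=2s_n$. With the absolute
constant $K=K(\delta_0/2)$, it gives $s_{n+K}\ge2s_n$. We take $\alpha=1/K$.
Since $s_n>s_{n-K}$ for large $n$, the index $m$ in \eqref{witness} can then be
found in $(n-K,n]$.

\emph{Moments.} Fix $k$ with $s_{n+k}\ge48s_n$ for all $n$. Fix
$p\ge\max(k,2)$ with $3^{1/p}<2^\alpha$. Put $Q=3^k$ and $a_n=\|\Theta_n\|_p$.
Among $Q$ independent copies of $\Theta_n$, the largest has $L^p$ norm at most
$3a_n$. For any $t>0$, the second largest has $L^p$ norm at most
$t+(Q^2P(\Theta_n>t))^{1/p}a_n$. Take $t=s_{n+K'}$ with $K'=K(Q^{-p-2})$. Then
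\eqref{glue} and \eqref{small} give
\[
a_{n+k}\le6\big(3a_n+Qs_{n+K'}+a_n\big).
\]
So $r_n=a_n/s_{n+K'}$ satisfies $r_{n+k}\le r_n/2+Q$, and is bounded. By
\eqref{depth},
\[
\|D_{n+1}\|_p\le3^{1/p}\|D_n\|_p+C_ps_{n+K'}.
\]
Iterating, and using $3^{1/p}<2^\alpha$ and \eqref{depth} again, we get
\begin{equation}\label{shifted}
\|D_n\|_p+\|Z_n\|_p\le C_p\,s_{n+K'}.
\end{equation}

\emph{Upper bound in \eqref{growth}.} The difference of $V_{\G_{n+i}}$ at two
corners has mean zero by \eqref{sym}. It is a function of the $3^i$ independent
traces of the $n$-cells. By Lemma \ref{l:pert}, replacing one cell $T$ by a
copy $T'$ changes it by at most $6(Z(T)+Z(T'))$. The Efron--Stein inequality
and \eqref{shifted} yield $\|\Theta_{n+i}\|_2\le C3^{i/2}s_{n+K'}$. By
Chebyshev's inequality, $s_{n+i}\le C3^{i/2}s_{n+K'}$ for all $n,i$. Shifting
$n$ by the constant $K'$ gives the upper bound. Now \eqref{shifted} becomes
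\eqref{moments}.

\emph{Proof of \eqref{big}.} Fix $i\ge1$. For large $n$, apply \eqref{witness}
at $n-i$, with $m\in(n-i-K,n-i]$. Then use \eqref{double} up to level $n$. This
bounds $P(\rho_n\ge2^{i-2}s_{n-i})$ below, uniformly in $n$. Finally,
$2^{i-2}s_{n-i}\ge c(2/\sqrt3)^is_n\ge Ms_n$ if $i$ is large.
\end{proof}

\section{Traps}\label{s:traps}

\subsection{Regular cells and traps}

Given constants $\Lambda\ge1$ and $M\ge100\Lambda$, write
$\lambda_l=\Lambda s_l$. An $l$-cell $U$ is \emph{regular} if
$D(U)\le\lambda_l$ and $Z(U)\le\lambda_l$. It is a \emph{trap} if
\[
Z(U)\le\lambda_l,\qquad D(U)\le Ms_l,\qquad
\max_{z\in U}\min_{b\in\partial U}g_b^U(z)\ge e^{100\lambda_l}.
\]
Seen from its corners, a trap is comparable to a regular cell.

\begin{lemma}\label{l:trap}
There are $\Lambda$, $M$, $\varepsilon>0$ and $l_0\ge2$ such that the following
hold for $m>l\ge l_0$.

\emph{(i)} With probability at least $1-2^{1-(m-l)}$, every chain
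$U_l\subset\dots\subset U_m=\G_m$, where $U_j$ is a $j$-cell, has fewer than
$(m-l)/3$ irregular cells among $U_{l+1},\dots,U_m$.

\emph{(ii)} An $l$-cell is a trap with probability at least $\varepsilon$.
\end{lemma}

\begin{proof}
(i) Fix one of the $3^{m-l}$ chains. Let $W_l=D(U_l)$. For $i>l$, let $W_i$ be
the sum of the depths of the two children of $U_i$ other than $U_{i-1}$. These
variables are independent, and $\|W_i\|_p\le C_ps_i$. By \eqref{glue},
$\Theta(U_j)\le6\sum_{i\le j}W_i$. Iterating \eqref{depth} and using
\eqref{growth}, we get for $j>l$
\[
\frac{D(U_j)+Z(U_j)}{s_j}\le\frac C{s_j}\sum_{i=l}^j(j-i+1)W_i
\le C'\max_{l\le i\le j}2^{-\alpha(j-i)/2}\,\frac{W_i}{s_i}.
\]
So if $U_j$ is irregular, then $i\le j<i+\nu_i$ for some $i$, where
\[
\nu_i=\Big\lceil\frac2\alpha\log_2^+\frac{C'W_i}{\Lambda s_i}\Big\rceil.
\]
The number of irregular cells is thus at most $\sum_i\nu_i$. By the moment
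bounds, $E\,12^{3\nu_i}\le2$ for all $i$ once $\Lambda$ is large. Then
$P(\sum_i\nu_i\ge(m-l)/3)\le2\cdot6^{-(m-l)}$. Sum over the chains.

(ii) Divide $U$ into nine $(l-2)$-cells, and let $z$ be the midpoint of a side
of $U$. Two of the cells, $S$ and $S'$, have $z$ as a corner. The other seven
form a connected set which contains $\partial U$ and the four remaining corners
of $S$ and $S'$. Require that the seven cells have $Z\le\lambda_l/7$, and that
$\rho(S,z),\rho(S',z)\ge101\lambda_l$. If $\Lambda$ is large, Proposition
\ref{p:scale} shows that this has probability at least some $2\varepsilon>0$
for all large $l$.

Paths through the seven cells show that $Z(U)\le\lambda_l$. Mean holding times
are at least $1$, so they also show that $g_b^U(y)\ge e^{-\lambda_l}$ for
$b\in\partial U$ and each of the four remaining corners $y$. The balance
equation of $k_S$ at $z$ implies
\begin{equation}\label{valve}
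\sum_yk_S(z,y)\le e^{-\rho(S,z)}\sum_yk_S(y,z),
\end{equation}
and likewise for $S'$. The balance equation of $g_b^U$ at $z$ now gives
$g_b^U(z)\ge e^{100\lambda_l}$. Finally, by \eqref{moments} we may choose $M$
with $P(D_l>Ms_l)\le\varepsilon$.
\end{proof}

These constants are fixed from now on.

\subsection{The favourite site of a cell}

Fix an $n$-cell $T$ and a corner $a$, and write $g=g_a^T$. Let $x_*$ be the
point where $g$ is largest, and let $U_0\subset U_1\subset\dots\subset U_n=T$
be cells of levels $0,\dots,n$ containing $x_*$. Ties are broken by a fixed
rule.

Let $U\subset T$ be a deterministic $l$-cell, with $l_0\le l<n$. Let $\hat g_U$
be the function $g$ computed after replacing $U$ by a triangle on $\partial U$
with all rates $1/2$. Put $\hat m_U=\max_{\partial U}\hat g_U$. These depend
only on the environment outside $U$. For $x\notin\partial T$ and
$B=\partial T\cup\{x\}$, we have $g(x)=q^B(a,x)/\sum_bq^B(x,b)$. Hence Lemma
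\ref{l:pert} gives
\begin{equation}\label{outside}
e^{-12Z(U)}\hat g_U\le g\le e^{12Z(U)}\hat g_U
\qquad\text{on }(T\setminus U)\cup\partial U.
\end{equation}
On $U$ we have $g=\sum_{b\in\partial U}g(b)g_b^U$. So by \eqref{basic},
\begin{equation}\label{inside}
\log\frac{\max_Ug}{\hat m_U}\in
\begin{cases}
[-12\lambda_l,\,13\lambda_l]&\text{if $U$ is regular,}\\
[88\lambda_l,\,Ms_l+12\lambda_l]&\text{if $U$ is a trap.}
\end{cases}
\end{equation}
Let $O_U$ be the event that $\hat g_U\le e^{25\lambda_l}\hat m_U$ on
$T\setminus U$. It is independent of the environment in $U$. By
\eqref{outside} and \eqref{inside},
\begin{equation}\label{switch}
\{U_l=U,\ U\text{ regular}\}\subset O_U,\qquad
O_U\cap\{U\text{ is a trap}\}\subset\{U_l=U\}.
\end{equation}

The cells $U_l$ are selected by the environment, so they need not be typical.
The next lemma shows that most of them are nevertheless regular.

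\begin{lemma}\label{l:half}
Let $l\ge l_0$ and $2l<n$. With probability at least $1-C2^{-l}$, more than
half of the cells $U_{l+1},\dots,U_{2l}$ are regular.
\end{lemma}

\begin{proof}
By \eqref{switch}, $\sum_UP(O_U)\le1/\varepsilon$, where the sum is over the
$m$-cells of $T$ and $l_0\le m<n$. So for any property $\mathcal F$ of
$m$-cells,
\begin{equation}\label{select}
P(U_m\text{ is regular and has }\mathcal F)
\le\varepsilon^{-1}P(\G_m\text{ has }\mathcal F).
\end{equation}
Suppose that at least half of the cells in question are irregular. Let $m$ be
the first level in $(2l,n)$ at which $U_m$ is regular, or $m=n$ if there is
none. Then at least $l/2+(m-2l-1)\ge(m-l)/3$ of the cells $U_{l+1},\dots,U_m$
are irregular. By Lemma \ref{l:trap}(i), together with \eqref{select} if $m<n$,
this has probability at most $\varepsilon^{-1}2^{1-(m-l)}$. Sum over $m>2l$.
\end{proof}

Call a random variable $\Phi$ \emph{sensitive at level $l$} if for each
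$l$-cell $U\subset T$ there is a random variable $\Phi_U$, depending only on
the environment outside $U$, such that on $\{U_l=U\}$
\begin{equation}\label{sens}
\Phi-\Phi_U\in
\begin{cases}
[-25\lambda_l,\,25\lambda_l]&\text{if $U$ is regular,}\\
[75\lambda_l,\,2Ms_l+25\lambda_l]&\text{if $U$ is a trap.}
\end{cases}
\end{equation}
The following estimate is a form of the multi-valued map argument used in
percolation.

\begin{proposition}\label{p:tie}
Let $l\ge l_0$ and $2l<n$. If $\Phi$ is sensitive at every level in $(l,2l]$,
then $P(|\Phi|\le s_l)\le C/l$.
\end{proposition}

\begin{proof}
Let $l<i\le2l$ and let $U$ be an $i$-cell. If $U_i=U$, $U$ is regular and
$|\Phi|\le s_l$, then $O_U\cap\{|\Phi_U|\le26\lambda_i\}$ occurs. This event is
independent of $U$ being a trap. If both happen, then $U_i=U$ and
$s_i\le\Phi\le3Ms_i$. Summing over $U$,
\[
\varepsilon\,P(U_i\text{ regular},\ |\Phi|\le s_l)\le P(s_i\le\Phi\le3Ms_i).
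\]
By \eqref{growth}, the intervals $[s_i,3Ms_i]$ have bounded overlap. So the sum
of the right side over $i$ is at most $C$. By Lemma \ref{l:half}, the sum of
the left side is at least $\varepsilon(l/2)\big(P(|\Phi|\le s_l)-C2^{-l}\big)$.
\end{proof}

\subsection{The width of a peak}

The ratio $\sum_xg(x)/g(x_*)$ corresponds to the effective width of a valley in
the work of Dembo, Gantert, Peres and Shi \cite{DGPS} on Sinai's walk. As they
do, we will pass from it to occupation times by summing over excursions.

\begin{proposition}\label{p:width}
For every $\eta>0$ there is $j$ such that, for all $n\ge j$,
\[
P\Big(\sum_{x\in T\setminus U_j}g(x)>\eta\,g(x_*)\Big)\le\eta.
\]
\end{proposition}

\begin{proof}
For $i<n$ put $\Gamma_i=\log g(x_*)-\log\max_{T\setminus U_i}g$. It is
nonnegative and non-decreasing in $i$. By \eqref{outside} and \eqref{inside},
$\Gamma_i$ is sensitive at every level in $[l_0,i]$. Indeed, take
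$\Phi_U=\log\hat m_U-\log\max_{T\setminus U'}\hat g_U$, where $U'$ is the
$i$-cell containing $U$.

Let $j\ge2l_0$ be a power of $2$. Apply Proposition \ref{p:tie} to
$\Gamma_{2l}$ for $l=j/2,j,2j,\dots$ with $2l<n$. With probability at least
$1-C/j$, we get $\Gamma_i\ge s_{\lfloor i/4\rfloor}$ for all $j\le i<n$. Then
\[
\sum_{x\in T\setminus U_j}g(x)\le g(x_*)\sum_{i\ge j}3^{i+2}
\exp(-s_{\lfloor i/4\rfloor}).
\]
By \eqref{growth}, the last sum tends to zero as $j\to\infty$.
\end{proof}

\subsection{Leaving a peak}

Let $T\subset\G_N$, and let $p_r(x,y)$ be the transition probabilities of the
walk on $\G_N$ alone. For $t\ge1$, put
\[
G(x,y)=\int_0^\infty e^{-r/t}p_r(x,y)\,dr\le t,\qquad
\Psi_i=\log G(x_*,x_*)-\log\max_{y\in\G_N\setminus U_i}G(x_*,y).
\]
The next estimate says that the time needed to leave the peak is rarely
comparable to $t$.

\begin{proposition}\label{p:leave}
For each $l\ge l_0$ there is $t_0(l)$ such that $P(|\Psi_{2l}|\le s_l)\le C/l$
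whenever $t\ge t_0(l)$ and $2l<n\le N$.
\end{proposition}

\begin{proof}
We check that $\Psi_{2l}$ is sensitive at each level $i\in(l,2l]$. Let $U$ be
an $i$-cell and $U'$ the $2l$-cell containing it. Work on the event that
$U_i=U$ and $U$ is regular or a trap. Note that $G$ is the Green function of
the walk killed at rate $1/t$. Let $g_b^\dagger$, $b\in\partial U$, be the
functions of \eqref{rep} for the killed walk on $\G_N$ and $B=\partial U$.
Decomposing at the last visit to $\partial U$,
\begin{equation}\label{lastexit}
G(x_*,y)=G^\circ(y)+\sum_{b\in\partial U}G(x_*,b)\,g_b^\dagger(y).
\end{equation}
Here $G^\circ$ counts the time before the first visit to $\partial U$. It
vanishes outside $U$ and is at most $e^{2D(U)}$.

The size of $U$ is bounded in terms of $l$. By \eqref{ell}, we can therefore
choose $t_0(l)$ so that two things hold in every environment:
$g_b^U/2\le g_b^\dagger\le g_b^U$ on $U$, and the killed walk reaches
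$\partial U$ from any point of $U$ with probability at least $1/2$.

Put $\mu=\max_{b\in\partial U}G(x_*,b)$. Mean holding times of the killed walk
are at least $1/2$, so $\mu\ge1/12$. For distinct corners $b,b'$, the balance
equation at $b'$ gives
\[
2G(x_*,b')\ge\sum_{z\in U}G(x_*,z)\,\omega(z,b')
\ge\tfrac12G(x_*,b)\,k_U(b,b').
\]
Thus $G(x_*,b)\in[\mu e^{-\lambda_i}/4,\,\mu]$ for all $b\in\partial U$. Define
\[
\Phi_U=-\log\max_{y\notin U'}\sum_{b\in\partial U}g_b^\dagger(y),
\]
which depends only on the environment outside $U$. Using \eqref{lastexit} for
$y=x_*$ and for $y\notin U'$, we find
\[
\log\sum_{b\in\partial U}g_b^U(x_*)-\lambda_i-\log8\ \le\
\Psi_{2l}-\Phi_U\ \le\ 2D(U)+\lambda_i+\log52.
\]
Finally, $\sum_bg_b^U(x_*)\ge\max_Ug/\max_{\partial U}g$. This ratio is always
at least $1$, and it is at least $e^{100\lambda_i}$ for a trap. This gives
\eqref{sens}, and Proposition \ref{p:tie} applies.
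\end{proof}

\section{Proof of Theorem \ref{t:slow}}\label{s:p1}

Call layer $j$ an \emph{$h$-barrier} if its two cells have prominence at least
$h$ at $u_j$ and at $v_j$ respectively. Consider then the trace on
$\partial\G_j\cup\{m_j,u_{j+1},v_{j+1}\}$. By \eqref{valve}, the total rate from
$u_j$, or from $v_j$, to the last three vertices is at most $e^{-h}$. In
particular $P_\omega(\tau_{j+1}\le t)\le te^{-h}$.

We begin with recurrence. Choose $b$ with $P(Z_n\le bs_n)\ge1/2$ for all $n$.
Consider the event that $Z_n\le bs_n$ and that layer $n$ is a
$(b+1)s_n$-barrier. By \eqref{big} and independence, its probability is bounded
below for large $n$. So it occurs infinitely often with positive probability.
On this event, the walk returns to $o$ after $\tau_n$ with probability at least
$1-e^{-s_n}$. Hence recurrence has positive $P$-probability. Recurrence means
that $k_{\G_n}(o,u_n)+k_{\G_n}(o,v_n)\to0$. By Lemma \ref{l:pert} this does not
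depend on finitely many rates, so it has probability one.

Next, by \eqref{big}, each large layer $j$ is a $2s_j$-barrier with probability
at least $c$, independently of the others. Looking at the layers
$n-k,\dots,n-1$, we get for $n-k$ large
\begin{equation}\label{confine}
\p(\log\tau_n\le s_{n-k})\le(1-c)^k+e^{-s_{n-k}}.
\end{equation}
In the other direction, \eqref{commute} gives
$E_\omega\tau_n\le3^{n+1}e^{2D_n}$. So for $n\ge2$,
\begin{equation}\label{escape}
P_\omega(\log\tau_n>2D_n+3n)\le e^{-n}.
\end{equation}
Together with Proposition \ref{p:scale}, these two bounds prove \eqref{tight}
and \eqref{growth}.

Finally, take $k=\lfloor n/2\rfloor$ in \eqref{confine}, and note that
$P(D_n>ns_n)\le Cn^{-2}$. By \eqref{escape} and the Borel--Cantelli lemma,
almost surely for large $n$,
\[
c\,2^{\alpha n/2}\le\log\tau_n\le Cn\,3^{n/2}.
\]
If $\tau_n\le t<\tau_{n+1}$, then $2^n\le X_t^*\le2^{n+1}$. Since
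$\log4/\log3>5/4$, we obtain \eqref{polylog} with $\beta=3/\alpha$.
\hfill$\Box$

\section{Proof of Theorem \ref{t:loc}}\label{s:p2}

Fix $\eta\in(0,1)$, and let $n_t=\min\{n:s_n\ge\log(2t)\}$. We choose four
constants $k,k',j,l$ in turn. All estimates are for large $t$.

By \eqref{confine}, choose $k$ so that $N=n_t+k$ satisfies
$\p(\tau_N\le2t)\le\eta$. At the cost of this error, we replace $X$ by the walk
on $\G_N$.

Put $n=n_t-k'$. Then $s_n\le C2^{-\alpha k'}\log t$. By \eqref{moments}, the
probability that some $n$-cell of $\G_N$ has depth above $(\log t)/10$ is at
most $C_p3^{k+k'}2^{-\alpha k'p}$. Fix $p$ with $2^{\alpha p}>3$, and choose
$k'$ to make this at most $\eta$. Since $n=O(\log\log t)$, \eqref{basic} shows
that, outside this event,
\begin{equation}\label{good1}
E_x\sigma_{\partial T}\le t^{1/4}\qquad
\text{for all $n$-cells $T\subset\G_N$ and all }x\in T.
\end{equation}

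There are $3^{k+k'+1}$ pairs $(T,a)$ formed by such a cell and one of its
corners. By Propositions \ref{p:width} and \ref{p:leave}, we can choose $j$ so
that, for every sufficiently large fixed $l\ge j$, with probability at least
$1-\eta$ all pairs satisfy
\begin{equation}\label{good2}
\sum_{x\in T\setminus U_j}g_a^T(x)\le\eta\sum_{x\in T}g_a^T(x),
\qquad|\Psi_{2l}|>s_l.
\end{equation}
Let $F_t$ be the union of the cells $U_j$ over all pairs. It has at most
$3^{k+k'+j+2}$ sites. Now fix an environment satisfying \eqref{good1} and
\eqref{good2}.

Let $I$ be a time interval, and $\ell_a$ the mean time spent at $a$ during $I$.
Split the path into excursions between corners of $n$-cells. By \eqref{good1},
the excursion in progress at either end of $I$ has mean remaining duration at
most $t^{1/4}$. The mean time spent at a non-corner $x\in T$ by excursions
started during $I$ is $\sum_a\ell_ag_a^T(x)$. Each corner belongs to at most
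two cells, so
\[
\sum_{(T,a)}\ell_a\sum_{x\in T}g_a^T(x)\le2|I|+\big(|I|+t^{1/4}\big).
\]
With \eqref{good2}, this gives
\begin{equation}\label{occupation}
E_\omega\int_I\one\{X_r\notin F_t\}\,dr
\le t^{1/4}+\sum_{(T,a)}\ell_a\sum_{x\in T\setminus U_j}g_a^T(x)
\le3\eta|I|+2t^{1/4}.
\end{equation}
The walk is a discrete chain run by a Poisson clock of rate one. So for
$0\le r\le t^{1/3}$, the laws of $X_t$ and $X_{t+r}$ differ by $O(t^{-1/6})$ in
total variation. Taking $I=[t,t+t^{1/3}]$ in \eqref{occupation}, we get
\begin{equation}\label{fixed}
P_\omega(X_t\notin F_t)\le4\eta.
\end{equation}

It remains to show that the walk does not divide its time between distant parts
of $F_t$. Let $y\in F_t$, and let $(T,a)$ be a pair with $y\in U_j$. If
$\dist(y,y')>4^l$, then $y'\notin U_{2l}$. Since $\dist(y,x_*)\le2^j$,
ellipticity gives
\[
G(o,y)\le G(y,y)\le C_j\,G(x_*,x_*),\qquad G(y,y')\le C_j\,G(x_*,y').
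\]
Recall that $G\le t$ and $|\Psi_{2l}|>s_l$. It follows that
\[
\int_0^tp_r(o,y)\,p_{t-r}(y,y')\,dr\le e\min\{G(o,y),G(y,y')\}
\le eC_j\,t\,e^{-s_l}.
\]
Sum over such $y,y'\in F_t$, and use \eqref{fixed} and \eqref{occupation} with
$I=[0,t]$. We obtain
\[
E_\omega\Big[\frac1t\int_0^t\one\{\dist(X_r,X_t)>4^l\}\,dr\Big]
\le8\eta+eC_j|F_t|^2e^{-s_l}.
\]
The bound on $|F_t|$ does not depend on $l$, so we can choose $l$ to make the
last term at most $\eta$. The exceptional events above have total probability
at most $3\eta$. Since $\eta$ is arbitrary, this proves \eqref{oneball}, and
\eqref{fixed} proves the statement about $F_t$.

Finally, a ball of radius $L$ has at most $5^L$ sites. By \eqref{oneball} and
Markov's inequality, $\p(\xi^*(t)\ge5^{-L}t/2)\ge1-2\eta$ for all large $t$.
Hence $\limsup\xi^*(t)/t>0$ with probability at least $1-2\eta$, for every
$\eta>0$. \hfill$\Box$

\end{document}
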